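\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\gk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\hp}{\widehat{\mathfrak p}}
\newcommand{\hK}{\widehat K}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}

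\title[Nilpotent orbit closures in classical symmetric pairs]
{Normality and regular functions of nilpotent orbit closures
in classical symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which nilpotent $K$-orbits have normal closure in the isotropy
representation of a classical symmetric pair, with no sphericity assumption.
The criterion is read off the signed Young diagram. Every normal closure has
rational singularities, and we deduce the graded $K$-module structure of its
coordinate ring.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\theta$ be an involution of a connected semisimple complex group $G$, let
$\g=\gk\oplus\p$ be the corresponding decomposition of the Lie algebra, and let
$K$ be the identity component of $G^\theta$. By Kostant and Rallis \cite{KR},
the nilpotent elements of $\p$ fall into finitely many $K$-orbits. We ask which
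of these orbits have normal closure. We consider the classical pairs, those of
types AI, AII, AIII, BDI, CI, CII and DIII, listed in Appendix~\ref{A}.

For adjoint orbits in classical Lie algebras the question was settled by Kraft
and Procesi \cite{KP1,KP2} and Sommers \cite{So}. For symmetric pairs the
answer is known when $\g=\mathfrak{sl}(n)$, up to one point. In type AIII all
closures are normal, being open subsets of affine Schubert varieties by a
construction of Lusztig \cite{Lu,Ma}. Ohta \cite{Oh1} proved that they are all
normal in type AII. In type AI, non-normal closures were found by Sekiguchi
\cite{Se} and Ohta \cite{Oh1}. Trevisiol \cite{Tr} classified the normal
closures of $\mathrm O(n)$-orbits, and left open the case of $\SO(n)$-orbits.

In the other types, Bravi, Chiriv\`\i\ and Gandini \cite{BCG} and Bravi and
Gandini \cite{BG1} decided the normality of $\ol{Ke}$ when $Ke$ is spherical
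(see \cite{BG2} for the exceptional pairs). Their method rests on wonderful
varieties, and a spherical orbit has no Jordan block of size greater than $3$.
For arbitrary orbits in types BDI, CI, CII and DIII, the closure order and the
minimal degenerations were studied by Ohta \cite{Oh2}, but we know of no
criterion for normality.

Here we give the complete answer for all classical pairs
(Theorem~\ref{thm:main}). In types CII and DIII every nilpotent orbit closure is
normal. In types AI, BDI and CI the obstruction is what we call a \emph{gap} in
the signed Young diagram: a length $j$ and a sign $s$ such that some row longer
than $j$ ends in $s$, while no row of length $j$ does. In type BDI only odd $j$
count, in type CI only even $j$, and in type AI there are no signs. The closure
is normal if and only if there is no gap, apart from three explicit families of
orbits in types AI and BDI, which have gaps and normal closure. All normal
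closures have rational singularities, which gives a formula for the
multiplicities in their coordinate rings (Corollary~\ref{cor:mult}).

The proof removes the first column of the diagram, as in \cite{KP1}. In place of
the auxiliary variety of Kraft and Procesi, we let the bilinear form defining
$K$ degenerate, so that only general linear groups act and removing a column
becomes a construction over a Grassmannian. We then use Koszul complexes and
Bott's theorem, following Kempf, Lascoux and Weyman \cite{We2}; the closest
model is Weyman's treatment of nilpotent matrices \cite{We1}. What makes the
induction work is a bound on the weights of all syzygies, which keeps them in
the box familiar from Kapranov's exceptional collection \cite{Ka}. Conversely, a
gap produces a function on the normalization whose $K$-type does not occur in
$\C[\p]$. For adjoint orbits of symplectic groups, a test for normality by
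multiplicities was given by Wong \cite{Wo}.

We do not treat exceptional pairs. When $\ol{Ke}$ is not normal, we do not
determine the $K$-module structure of the normalization, which is done in
\cite{BCG} for spherical orbits; see Remark~\ref{rem:open}.

Section~1 describes the nilpotent orbits in terms of pairs of bilinear forms.
Section~2 proves the criterion for the full isometry group, which may be
disconnected. Section~3 passes to the connected group $K$ and computes the
regular functions.

\subsection*{Notation}
For a non-increasing sequence of integers $\nu$, we denote by $S_\nu E$ the
simple $\GL(E)$-module of highest weight $\nu$, and similarly for vector
bundles. The stabilizer of $x$ in a group $H$ is $H_x$. Rational singularities
are understood to be normal.

\section{Pairs of forms}

In this section we set up a framework which contains all the classical pairs
and is stable under removal of a column.

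\subsection{Graded forms}
Fix a finite set $I$, two permutations $\sigma,\tau$ of $I$ with
$\sigma^2=\tau^2=\mathrm{id}$, and a sign $\varepsilon=\pm1$. Let
$E=\bigoplus_{v\in I}E_v$ be a graded vector space, grade $E^*$ by the spaces
$E_v^*$, and set $G_E=\prod_v\GL(E_v)$. By a \emph{form} we mean a bilinear form
which is symmetric if $\varepsilon=1$ and skew-symmetric if $\varepsilon=-1$.

Let $\sB_\sigma(E)$ be the space of forms $\varphi$ on $E$ such that
$\varphi(E_v,E_w)=0$ for $w\neq\sigma v$, and let $\sS_\sigma(E)$ be its dual.
Thus $\sS_\sigma(E)$ has one summand $E_v\otimes E_{\sigma v}$ for each
two-element orbit of $\sigma$, and one summand $S^2E_v$ or $\Lambda^2E_v$,
according to $\varepsilon$, for each fixed point. Set
\[
\cW(E)=\sB_\sigma(E)\times\sB_\tau(E^*),\qquad A(E)=\C[\cW(E)].
\]
We regard $(\varphi,\psi)\in\cW(E)$ as a pair of maps $\varphi\colon E\to E^*$,
$\psi\colon E^*\to E$. The endomorphism $x=\psi\varphi$ sends $E_v$ to
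$E_{\tau\sigma v}$.

If $x$ is nilpotent, it has a Jordan basis of homogeneous vectors. Its
\emph{diagram} $\lambda$ has one row for each Jordan chain, with boxes labelled
by the degrees of the vectors. A row \emph{ends in} $v$ if its vector in
$\ker x$ has degree $v$. The diagram is equivalent to the numbers
\[
k_j(v)=\dim\big(E_v\cap\ker x\cap\im x^{j-1}\big)\qquad(j\geq1,\ v\in I),
\]
which count the rows of length at least $j$ ending in $v$.

\begin{definition}
A pair $(j,v)$ is \emph{orthogonal} if $\varepsilon=1$ and
$(\tau\sigma)^{j-1}\tau v=v$. It is a \emph{gap} of $\lambda$ if it is
orthogonal and $k_j(v)=k_{j+1}(v)>0$.
\end{definition}

Let $W_\lambda^\circ\subset\cW(E)$ be the locally closed set of pairs with $\psi$
non-degenerate and $x$ of diagram $\lambda$. We only consider diagrams for which
it is non-empty, and we denote its closure by $W_\lambda$.

\subsection{Nilpotent orbits}
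Fix a non-degenerate $\psi$, let $\hK\subset G_E$ be its stabilizer, and let
$\hp=\{\psi\varphi:\varphi\in\sB_\sigma(E)\}$. The elements of $\hp$ are
self-adjoint for the form $\psi^{-1}$ on $E$; we write $\dagger$ for adjoints.
Let $\cO_\lambda\subset\hp$ be the cone of elements with diagram $\lambda$.

This is a single $\hK$-orbit, by a standard argument. If
$x,y\in\cO_\lambda$, then $y=\gamma x\gamma^{-1}$ with $\gamma\in G_E$, and
$\gamma^\dagger\gamma$ commutes with $x$. Choose a square root $c$ of
$\gamma^\dagger\gamma$ which is a polynomial in it. Then $\gamma c^{-1}\in\hK$
conjugates $x$ to $y$.

Since $G_E$ is transitive on the non-degenerate elements of $\sB_\tau(E^*)$,
\begin{equation}\label{eq:open}
\{(\varphi,\psi)\in W_\lambda:\psi\text{ non-degenerate}\}
\simeq G_E\times_{\hK}\ol\cO_\lambda .
\end{equation}

Appendix~\ref{A} gives the data $(I,\sigma,\tau,\varepsilon)$ for each classical
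pair. In every case the nilpotent $K$-orbits in $\p$ are the connected
components of the orbits $\cO_\lambda$.

\subsection{Removing a column}\label{ss:column}
Let $(\varphi,\psi)\in\cW(E)$ with $\psi$ non-degenerate. Set
$Q=E/\ker\varphi$ and $E'=Q^*=\im\varphi\subset E^*$. Let $\varphi'$ be the
restriction of $\psi$ to $E'$, and let $\psi'$ be the non-degenerate form
induced by $\varphi$ on $Q=(E')^*$. Then $(\varphi',\psi')$ is a pair of forms
on $E'$ and its dual, with the roles of $\sigma$ and $\tau$ exchanged. We always
make this exchange when speaking of $E'$.

The endomorphism $x'=\psi'\varphi'$ is the restriction of $\varphi\psi$ to $E'$.
Hence $\psi$ gives an isomorphism $E'\to\im x$, which sends $E'_v$ into
$E_{\tau v}$ and intertwines $x'$ with $x$. It follows that $x$ has diagram
$\lambda$ if and only if $\dim(E_v\cap\ker\varphi)=k_1(v)$ for all $v$ and $x'$
has the diagram $\lambda'$ defined by
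\[
k'_j(v)=k_{j+1}(\tau v).
\]
From $(\tau\sigma)^j=\tau(\sigma\tau)^{j-1}\sigma$ we see that $(j,v)$ is a gap
of $\lambda'$ if and only if $(j+1,\tau v)$ is a gap of $\lambda$.

\section{Gaps and singularities}

The aim of this section is the following theorem, valid for arbitrary
$(I,\sigma,\tau,\varepsilon)$.

\begin{theorem}\label{thm:gap}
The following are equivalent:
\begin{itemize}
\item[(i)] $\lambda$ has no gap;
\item[(ii)] $\ol\cO_\lambda$ has rational singularities;
\item[(iii)] $\ol\cO_\lambda$ is normal.
\end{itemize}
\end{theorem}

The implication (ii)$\Rightarrow$(iii) is clear. We prove (i)$\Rightarrow$(ii)
in Section~\ref{ss:nogap} and (iii)$\Rightarrow$(i) in Section~\ref{ss:gap}.
For larger sets $I$ the theorem concerns self-dual representations of longer
cyclic quivers. Related results for symmetric quivers of finite type are in
\cite{Lov,KLR}.

\subsection{Cohomology on Grassmannians}
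We recall Bott's theorem \cite[Corollary~4.1.9]{We2}. Let
$0\to R\to V\otimes\cO\to Q\to0$ be the tautological sequence on a Grassmannian,
with $R$ of rank $\kappa$, $Q$ of rank $r$ and $n=\kappa+r$. Set
$\rho=(n-1,\dots,1,0)$. If $(\alpha,\beta)+\rho$ has a repeated entry, then
$S_\alpha Q\otimes S_\beta R$ has no cohomology. Otherwise let $\nu+\rho$ be its
decreasing rearrangement. Then the only cohomology is $S_\nu V$, in degree equal
to the length of the rearranging permutation. In particular
\begin{equation}\label{eq:bott}
\nu_1=\max(\alpha_1,\ \beta_1-r),\qquad
\nu_n=\min(\alpha_r+\kappa,\ \beta_\kappa),
\end{equation}
where terms involving an empty sequence are omitted.

Fix a diagram $\lambda$. Let $X$ be the product of Grassmannians parametrizing
the graded quotients $E\to Q$ whose kernel $R$ has $\dim R_v=k_1(v)$. Since
$W_\lambda^\circ\neq\varnothing$, the bundles $Q_v$ and $Q_{\sigma v}$ have the
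same rank $r(v)$. Let $\xi$ be the kernel of
$\sS_\sigma(E)\otimes\cO_X\to\sS_\sigma(Q)$, and set
\[
u_\lambda(v)=k_1(\sigma v)+\delta(v),\qquad
\delta(v)=\begin{cases}
1&\text{if }\varepsilon=1,\ \sigma v=v,\ k_1(v)>0,\\
0&\text{otherwise.}\end{cases}
\]
We say that a $G_E$-module is \emph{bounded by} a function $u$ on $I$ if, for
each simple constituent $\bigotimes_vS_{\nu_v}E_v$, all entries of $\nu_v$ lie
in $[0,u(v)]$.

\begin{lemma}\label{lem:bott}
Let $\mathcal U=\bigotimes_vS_{\mu_v}Q_v$, where all entries of $\mu_v$ lie in
$[-k_1(v),0]$.
\begin{enumerate}
\item $H^i(X,\mathcal U\otimes\Sym\sS_\sigma(Q))=0$ for $i>0$.
\item The map $\Sym\sS_\sigma(E)\to H^0(X,\Sym\sS_\sigma(Q))$ is surjective.
\item $H^i(X,\mathcal U\otimes\Lambda^j\xi)$ is bounded by $u_\lambda$ for all
$i,j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The bundle is a direct sum of bundles $\bigotimes_vS_{\alpha_v}Q_v$, where
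all entries of $\alpha_v$ are at least $-k_1(v)$. Consider one factor
$S_\alpha Q$, with $\kappa=k_1(v)$. If $\alpha_r\geq0$, it has cohomology only
in degree $0$. If $-\kappa\leq\alpha_r<0$, the entry $\alpha_r+\kappa$ of
$(\alpha,0)+\rho$ equals one of its last entries $\kappa-1,\dots,0$, so there is
no cohomology.

(2) Each graded piece of $\Sym\sS_\sigma$ is a direct sum of tensor products of
Schur functors indexed by partitions. For a partition $\alpha$, the map
$S_\alpha E_v\to H^0(S_\alpha Q_v)$ is an isomorphism unless $S_\alpha Q_v=0$.

(3) The bundle $\xi$ has a filtration with associated graded bundle
\[
\sS_\sigma(R)\oplus\bigoplus_vR_v\otimes Q_{\sigma v}.
\]
Choose bases in the fibres of $R$ and $Q$, and take the induced monomial basis
here. A basis vector of $Q_v$ occurs a total of $k_1(\sigma v)$ times in these
monomials, and one of $R_v$ at most $\dim E_{\sigma v}+\delta(v)$ times. The
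term $\delta(v)$ accounts for its square. A weight of the exterior algebra is
the weight of a product of distinct monomials. Hence
$\mathcal U\otimes\Lambda^j\xi$ is filtered by bundles
$\bigotimes_vS_{\alpha_v}Q_v\otimes S_{\beta_v}R_v$, where the entries of
$\alpha_v$ and of $\beta_v$ lie respectively in
\[
[-k_1(v),\ k_1(\sigma v)]\qquad\text{and}\qquad
[0,\ \dim E_{\sigma v}+\delta(v)].
\]
Since $\dim E_{\sigma v}-r(v)=k_1(\sigma v)$, the claim follows from
\eqref{eq:bott}.
\end{proof}

\subsection{Diagrams without gaps}\label{ss:nogap}
By \eqref{eq:open}, the implication (i)$\Rightarrow$(ii) is a consequence of the
next proposition. The bound on the syzygies is included to carry the induction.

\begin{proposition}\label{prop:induction}
Suppose that $\lambda$ has no gap. Then $W_\lambda$ is irreducible and has
rational singularities, and $\Tor_i^{A(E)}(\C[W_\lambda],\C)$ is bounded by
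$u_\lambda$ for all $i$.
\end{proposition}

\begin{proof}
We argue by induction on $\dim E$, for all choices of $\sigma$ and $\tau$ at
once. The case $E=0$ is trivial. If $E\neq0$, then $\dim E'<\dim E$ and
$\lambda'$ has no gap, so the proposition holds for $\lambda'$.

\emph{Step 1: a birational model.} Consider the subbundle
$\mathcal V=\sB_\sigma(Q)\times\sB_\tau(E^*)$ of $X\times\cW(E)$, and the
surjection of vector bundles on $X$
\[
\mathcal V\longrightarrow\sB_\tau(Q^*)\times\sB_\sigma(Q),\qquad
(\varphi,\psi)\longmapsto(\psi|_{Q^*},\varphi).
\]
The target has fibre $\cW(E')$, so it contains a fibre bundle with fibre
$W_{\lambda'}$. Let $\wt W\subset\mathcal V$ be the preimage of this bundle.
Locally on $X$, it is the product of $X$, $W_{\lambda'}$ and an affine space.
Thus $\wt W$ is irreducible and has rational singularities.

Let $\pi\colon\wt W\to\cW(E)$ be the projection, which is proper. The conditions
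that $\psi$ be non-degenerate and that
$(\psi|_{Q^*},\varphi)\in W_{\lambda'}^\circ$ define an open subset of $\wt W$,
on which $Q=E/\ker\varphi$. By Section~\ref{ss:column}, $\pi$ maps this subset
bijectively onto $W^\circ_\lambda$. Hence $W_\lambda=\pi(\wt W)$ is irreducible,
and $\pi\colon\wt W\to W_\lambda$ is birational.

\emph{Step 2: a resolution of $\cO_{\wt W}$.} As $W_{\lambda'}$ is a cone,
$\C[W_{\lambda'}]$ has a finite minimal graded $G_{E'}$-equivariant free
resolution. Its terms are $U_i\otimes A(E')$, where $U_0=\C$ and
$U_i=\Tor_i^{A(E')}(\C[W_{\lambda'}],\C)$ is bounded by $u_{\lambda'}$. Now
$u_{\lambda'}(v)=k_2(v)+1$ if $(1,v)$ is orthogonal and $k_2(v)>0$, and
$u_{\lambda'}(v)=k_2(v)$ otherwise. Since $(1,v)$ is not a gap,
\[
u_{\lambda'}(v)\leq k_1(v)\qquad\text{for all }v.
\]
Let $\mathcal U_i$ be the bundle on $X$ obtained from $U_i$ by replacing $E'$
with $Q^*$. By this inequality, it is a direct sum of bundles as in
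Lemma~\ref{lem:bott}. A surjection of vector bundles is flat, so the resolution
pulls back to an exact sequence
\[
0\to\mathcal U_m\otimes\cO_{\mathcal V}\to\dots\to
\mathcal U_1\otimes\cO_{\mathcal V}\to\cO_{\mathcal V}\to\cO_{\wt W}\to0 .
\]

\emph{Step 3: rational singularities.} By Lemma~\ref{lem:bott}(1),
\[
H^j(\mathcal V,\mathcal U_i\otimes\cO_{\mathcal V})
=H^j(X,\mathcal U_i\otimes\Sym\sS_\sigma(Q))\otimes\C[\sB_\tau(E^*)]=0
\quad\text{for }j>0.
\]
Therefore $H^j(\wt W,\cO)=0$ for $j>0$. Setting
$M_i=H^0(\mathcal V,\mathcal U_i\otimes\cO_{\mathcal V})$, we also get an exact
sequence
\begin{equation}\label{eq:M}
0\to M_m\to\dots\to M_0\to H^0(\wt W,\cO)\to0 .
\end{equation}
By Lemma~\ref{lem:bott}(2), $A(E)$ surjects onto $M_0$, hence onto
$H^0(\wt W,\cO)$. Thus $H^0(\wt W,\cO)=\C[W_\lambda]$. We have shown that
$R\pi_*\cO_{\wt W}=\cO_{W_\lambda}$. Composing $\pi$ with a resolution of
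singularities of $\wt W$, we conclude that $W_\lambda$ has rational
singularities.

\emph{Step 4: the syzygies.} The Koszul complex with terms
$\Lambda^j\xi\otimes A(E)$ resolves $\cO_{\mathcal V}$ on $X\times\cW(E)$, and
its differentials vanish at the origin of $\cW(E)$. Since
$\mathcal U_i\otimes\cO_{\mathcal V}$ has no higher cohomology, it follows
\cite[Theorem~5.1.2]{We2} that
\[
\Tor_l^{A(E)}(M_i,\C)=\bigoplus_{j\geq0}
H^j(X,\mathcal U_i\otimes\Lambda^{l+j}\xi).
\]
This is bounded by $u_\lambda$, by Lemma~\ref{lem:bott}(3). By \eqref{eq:M},
every simple constituent of $\Tor^{A(E)}_\bullet(\C[W_\lambda],\C)$ occurs in
some $\Tor^{A(E)}_\bullet(M_i,\C)$. This completes the induction.
\end{proof}

\subsection{Diagrams with a gap}\label{ss:gap}
Let $\varepsilon=1$ and $x\in\cO_\lambda$. For an orthogonal pair $(j,v)$, set
\[
U_{j,v}=E_v\cap\im x^{j-1}.
\]
The symmetric tensor $x^{j-1}\psi\in E\otimes E$ maps $E_v^*$ onto $U_{j,v}$,
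and so defines a non-degenerate element of $S^2U_{j,v}$. Put $a=\dim U_{j,v}$.
The $\hK$-equivariant polynomial map
\begin{equation}\label{eq:square}
\hp\to\Lambda^aE_v\otimes\Lambda^aE_v,\qquad
y\mapsto\Lambda^a\big(y^{j-1}\psi|_{E_v^*}\big),
\end{equation}
is homogeneous of degree $a(j-1)$. Its value at $x$ is $w\otimes w$, for a
generator $w$ of the line $\det U_{j,v}\subset\Lambda^aE_v$. In particular,
$\hK_x$ acts on this line by a character whose square is trivial.

\begin{lemma}\label{lem:det}
Let $(j,v)$ be orthogonal with $k_j(v)=k_{j+1}(v)$, and set $v'=\tau\sigma v$.
Then $(j+2,v')$ is orthogonal, $\det U_{j,v}\simeq\det U_{j+2,v'}$ as
$\hK_x$-modules, and
\[
\dim U_{j,v}-\dim U_{j+2,v'}=2k_j(v).
\]
\end{lemma}

\begin{proof}
We have $(\tau\sigma)^{j+1}\tau v'=(\tau\sigma)^j\tau v=v'$, which is the first
claim. The space $U=U_{j,v}$ has a non-degenerate $\hK_x$-invariant scalar
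product, given by $\langle x^{j-1}\psi\eta,u\rangle=\eta(u)$ for
$\eta\in E_v^*$. Write $x=\psi\varphi$ and let
\[
C=E_v\cap\im x^j=x^{j-1}\psi\,\varphi(E_{\sigma v}).
\]
Then $C^\perp=U\cap\ker x$ has dimension $k_j(v)$, and $C\cap C^\perp$ has
dimension $k_{j+1}(v)$. So $C^\perp\subset C$. The filtration
$C^\perp\subset C\subset U$ has quotients $C^\perp$,
$C/C^\perp\simeq xC=U_{j+2,v'}$ and $U/C\simeq(C^\perp)^*$. The other claims
follow.
\end{proof}

\begin{lemma}\label{lem:root}
Let $H$ be $\hK$ or its identity component, let $N$ be an $H$-module, and let
$0\neq w\in N$ be fixed by $H_x$. Let $g\colon\hp\to N\otimes N$ be an
equivariant polynomial map, homogeneous of degree $d$, with $g(x)=w\otimes w$.
If $\ol{Hx}$ is normal, there is a non-zero equivariant polynomial map
$\hp\to N$, homogeneous of degree $d/2$.
\end{lemma}

\begin{proof}
The cone $\ol{Hx}$ is connected and normal, hence irreducible. The morphism
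$f\colon Hx\to N$, $\gamma x\mapsto\gamma w$, satisfies $f\otimes f=g$. So the
square of each coordinate of $f$ is a homogeneous element of $\C[\ol{Hx}]$ of
degree $d$. By normality $f$ is regular on $\ol{Hx}$, and it is homogeneous of
degree $d/2$. By complete reducibility it extends equivariantly to $\hp$.
\end{proof}

\begin{proof}[Proof of \textup{(iii)$\Rightarrow$(i)}]
Suppose that $\ol\cO_\lambda$ is normal and that $(j,v)$ is a gap. Let $a$ and
$a'$ be the dimensions of $U_{j,v}$ and $U_{j+2,v'}$. By Lemma~\ref{lem:det} we
have $a>a'$, and $\hK_x$ acts trivially on
$\det U_{j,v}\otimes\det U_{j+2,v'}$. Apply Lemma~\ref{lem:root} to the tensor
product of the two maps \eqref{eq:square}. We get a non-zero $\hK$-equivariant
polynomial map
\[
\hp\longrightarrow\Lambda^aE_v\otimes\Lambda^{a'}E_{v'}.
\]
The group $\hK$ is a product of orthogonal and general linear groups. By the
first fundamental theorem of invariant theory, every equivariant polynomial map
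in $y\in\hp$ with values in $E_v^{\otimes a}\otimes E_{v'}^{\otimes a'}$ is a
linear combination of contractions. Each contraction is a product of traces
$\operatorname{tr}(y^i|_{E_w})$ and of graded components of tensors $y^i\psi$,
the latter joining the $a+a'$ factors in pairs. Since $a>a'$, some pair lies
among the first $a$ factors. But $y^i\psi$ is symmetric, so the contraction
vanishes in $\Lambda^aE_v\otimes\Lambda^{a'}E_{v'}$. This is a contradiction.
\end{proof}

\section{Normality and regular functions}

We return to a classical symmetric pair and to the connected group $K$. In type
BDI we write $(\pm j)^a$ for $a$ rows of odd length $j$ ending in $\pm$. Rows of
even length come in pairs with opposite signs, and we write them without sign.
The meaning of a gap in each type is recalled in Appendix~\ref{A}.

\begin{theorem}\label{thm:main}
Let $(\g,\gk)$ be a classical symmetric pair, and let $e\in\p$ be nilpotent with
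diagram $\lambda$.
\begin{enumerate}
\item In types \textup{AII, AIII, CII} and \textup{DIII}, $\ol{Ke}$ is normal.
\item In type \textup{CI}, $\ol{Ke}$ is normal if and only if $\lambda$ has no
gap.
\item In type \textup{AI}, $\ol{Ke}$ is normal if and only if $\lambda$ has no
gap or $\lambda=(2^a)$.
\item In type \textup{BDI}, $\ol{Ke}$ is normal if and only if $\lambda$ has no
gap or, up to exchanging the signs, $\lambda$ is one of
\begin{itemize}
\item[(a)] $((+3)^a,2^{2r},(-1)^b)$ with $b>0$ or $ar=0$,
\item[(b)] $((-5)^a,(-1)^b)$ with $a,b>0$.
\end{itemize}
\end{enumerate}
Whenever $\ol{Ke}$ is normal, it has rational singularities. In particular it is
Cohen--Macaulay.
\end{theorem}

\begin{remark}
The spherical orbits of type BDI have rows of length at most $3$, at most one of
them of length $3$. Among these, the theorem gives a non-normal closure exactly
for $(+3,2^{2r},(+1)^c)$ with $r>0$ and $c\geq0$, up to exchanging the signs.
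This agrees with \cite[Theorem~3.1]{BCG}. In general the normality of $\ol{Ke}$
is not determined by $Ge$. For $(\mathfrak{sp}(6),\mathfrak{gl}(3))$ and the
partition $(4,2)$, the closure is normal exactly when the two rows end in the
same sign.
\end{remark}

If $\lambda$ has no gap, then the cone $\ol\cO_\lambda$ is normal by
Theorem~\ref{thm:gap}. It is therefore irreducible, and $\cO_\lambda=Ke$. So
Theorem~\ref{thm:gap} settles all diagrams without gaps, as well as all diagrams
for which $\cO_\lambda$ is connected. This covers every type except AI and BDI,
since $\hK$ is connected in the other types.

In types AI and BDI, the element $e$ is an orthogonal direct sum of its odd rows
and of blocks formed by its even rows (see \cite{Oh2} or \cite[\S9.3]{CM}). The
map which is $-1$ on one odd row and $1$ on the orthogonal complement belongs to
$\hK_e$. In type AI it has determinant $-1$. In type BDI it has determinant $-1$
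on $E_s$ and $1$ on $E_{-s}$, where $s$ is the sign of the central box of the
row. Hence, if $\cO_\lambda$ is disconnected, then:
\begin{itemize}
\item[-] in type AI, all rows have even length;
\item[-] in type BDI, for some sign $s$, no odd row has central box $s$.
\end{itemize}
It remains to show that, under these conditions, a normal closure belongs to one
of the three listed families, and that these families have rational
singularities.

\subsection{Disconnected cases: necessity}

\begin{lemma}\label{lem:cov}\leavevmode
\begin{enumerate}
\item If $V$ is an orthogonal space and $0<a<\dim V$, every $\SO(V)$-equivariant
polynomial map $S^2V\to\Lambda^aV$ is zero.
\item In type \textup{BDI}, let $0<a<\dim E_{-s}$, and let
$f\colon\p\to\Lambda^aE_{-s}$ be a non-zero homogeneous $K$-equivariant
polynomial map. Then $\deg f\geq\dim E_s$ and $\dim E_{-s}\geq\dim E_s$.
\end{enumerate}
\end{lemma}

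\begin{proof}
(1) A general element of $S^2V$ is diagonal in some orthonormal basis. Its
stabilizer contains all even sign changes of this basis, and these fix no
non-zero vector of $\Lambda^aV$.

(2) The coordinates of $f$ are $\SO(E_s)$-invariants of $\dim E_{-s}$ vectors in
$E_s$. Such invariants are generated by scalar products and determinants. The
determinants have degree $\dim E_s$, and exist only if
$\dim E_{-s}\geq\dim E_s$. So, if either inequality fails, $f$ factors through
the Gram map $\p\to S^2E_{-s}$. By complete reducibility the second factor can
be taken $\SO(E_{-s})$-equivariant, and then it vanishes by (1).
\end{proof}

\subsubsection{Type \textup{AI}}
Suppose that all rows are even and $\ol{Ke}$ is normal. By Lemma~\ref{lem:det}
with $j=1$, the group $K_e\subset\SO(E)$ acts trivially on $\det(\im e^2)$. If
$e^2\neq0$, then \eqref{eq:square} and Lemma~\ref{lem:root} contradict
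Lemma~\ref{lem:cov}(1). Hence $\lambda=(2^a)$.

\subsubsection{Type \textup{BDI}}

\begin{lemma}\label{lem:BDI}
Suppose that $\ol{Ke}$ is normal and that no row of length $1$ has sign $s$.
\begin{enumerate}
\item Either $e^2E_{-s}=0$, or no row ends in $s$.
\item If moreover no row of length $3$ ends in $-s$, and
$\dim E_s<\dim E_{-s}$, then $e^4E_s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $K_e$ acts trivially on $\det E_s$. By Lemma~\ref{lem:det} for
$(1,s)$, it acts trivially on $\det(e^2E_{-s})$, and
$a=\dim e^2E_{-s}=\dim E_s-2k_1(s)$. Suppose $a>0$. Then $a<\dim E_{-s}$, because
$e$ is nilpotent. By \eqref{eq:square} and Lemma~\ref{lem:root} there is a
non-zero equivariant map $\p\to\Lambda^aE_{-s}$ of degree $a$.
Lemma~\ref{lem:cov}(2) gives $a\geq\dim E_s$, that is, $k_1(s)=0$.

(2) Applying Lemma~\ref{lem:det} also to $(3,-s)$, we see that $K_e$ acts
trivially on $\det(e^4E_s)$. If $a=\dim e^4E_s>0$, we get in the same way a
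non-zero homogeneous equivariant map $\p\to\Lambda^aE_s$, with $a<\dim E_s$.
Lemma~\ref{lem:cov}(2) then gives $\dim E_s\geq\dim E_{-s}$, a contradiction.
\end{proof}

Suppose now that $\ol{Ke}$ is normal and that no odd row has central box $+$.
Then rows of length $\equiv1\pmod4$ end in $-$, and rows of length
$\equiv3\pmod4$ end in $+$. Lemma~\ref{lem:BDI}(1) with $s=+$ leaves two
possibilities.

First, let $e^2E_-=0$. No row contains three consecutive boxes $-+-$, so
$\lambda=((+3)^a,2^{2r},(-1)^b)$. If $b=0$, then Lemma~\ref{lem:BDI}(1) with
$s=-$ gives $a=0$ or $r=0$. This is family (a).

Second, suppose that no row ends in $+$. Then all rows have length
$\equiv1\pmod4$ and end in $-$, so $\dim E_+<\dim E_-$. By
Lemma~\ref{lem:BDI}(2) we have $e^4E_+=0$, whence $\lambda=((-5)^a,(-1)^b)$. Here
$a>0$, as $E_+\neq0$. Lemma~\ref{lem:BDI}(1) with $s=-$ excludes $b=0$. This is
family (b).

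\subsection{Disconnected cases: sufficiency}
We use the following theorem of L\H orincz \cite[Theorem~1.4]{Lo}, which extends
a result of Kempf \cite{Ke}.

\begin{theorem}\label{thm:collapse}
Let $H$ be a connected reductive group, $P\subset H$ a parabolic subgroup and $M$
a finite-dimensional $H$-module. Let $Y\subset M$ be an irreducible closed
$P$-stable subvariety on which the unipotent radical of $P$ acts trivially. Then
$H\cdot Y$ has rational singularities if and only if $Y$ does.
\end{theorem}

\subsubsection{The family $(2^a)$ of type \textup{AI}}\label{sss:AI}
The subspace $L=\im e$ is Lagrangian, and $\ol{Ke}=K\cdot S^2L$.
Theorem~\ref{thm:collapse} applies to $Y=S^2L$ and the stabilizer of $L$. (This
case is already covered by \cite{Ke}.)

\subsubsection{Family \textup{(a)}}
The subspace $L=eE_-$ is isotropic of dimension $a+r=\frac12\dim E_+$, and
$e\in L\otimes E_-\subset E_+\otimes E_-=\p$. Let $Y$ be the closure of the orbit
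of $e$ under $\GL(L)\times\SO(E_-)$. This group is a Levi factor of the
stabilizer of $L$, both in $K$ and in
\[
K^+=\SO(E_+\oplus\C)\times\SO(E_-).
\]
In both cases the unipotent radical acts trivially on $Y$. By
Theorem~\ref{thm:collapse}, $\ol{Ke}=K\cdot Y$ has rational singularities if and
only if $\ol{K^+e}=K^+\cdot Y$ does.

The diagram of $e$ for the larger pair is $((+3)^a,2^{2r},+1,(-1)^b)$. If $b>0$
or $r=0$ it has no gap, and Theorem~\ref{thm:gap} concludes. In the remaining
case $a=b=0$ it is $(2^{2r},+1)$. After exchanging the signs, this is a diagram
of family (a) with $b=1$, which has just been treated.

\subsubsection{Family \textup{(b)}}
Here $\dim E_+=2a$ and $q=\dim E_-=3a+b$. Identify $\p$ with $\Hom(E_+,E_-)$, and
let $\mu\colon\p\to S^2E_+$ be the map $z\mapsto z^\dagger z$. Then
$\cO_\lambda$ consists of the injective $z$ such that $\mu(z)$ has Jordan type
$(2^a)$. For a Lagrangian subspace $L\subset E_+$, consider the scheme
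\[
N_L=\mu^{-1}(S^2L)=\{z\in\p: z(L)\perp z(E_+)\}.
\]
It is defined by $c=a^2+\binom{a+1}2$ equations.

\begin{lemma}\label{lem:N}
$N_L$ is a reduced and irreducible complete intersection of codimension $c$,
with rational singularities.
\end{lemma}

\begin{proof}
Let $\wt N$ be the variety of pairs $(S,z)$, where $S\subset E_-$ is isotropic of
dimension $a$, $z(L)\subset S$ and $z(E_+)\subset S^\perp$. It is a vector bundle
with fibre $S^{\oplus a}\oplus(S^\perp)^{\oplus a}$ over an orthogonal
Grassmannian, which is irreducible of dimension $a(q-a)-\binom{a+1}2$. Thus
$\dim\wt N=2aq-c$.

Let $z\in N_L$ and $i=\dim z(L)$. The fibre of $\wt N\to N_L$ over $z$ consists
of the isotropic $(a-i)$-dimensional subspaces of $z(E_+)^\perp/z(L)$. This
quadratic space has dimension at least $2(a-i)+b$. So the fibre is a point if
$i=a$, and is non-empty of positive dimension if $i<a$. Therefore $N_L$ is
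irreducible of codimension $c$, and the locus $i<a$ has codimension at least $2$
in it.

Write $z=(z_1,z_2)$ with respect to $L$ and a complement. The equations are
$z_1^\dagger z_1=0$ and $z_1^\dagger z_2=0$, and their differentials are
independent when $z_1$ is injective. By Serre's criterion, the complete
intersection $N_L$ is reduced and normal.

The orthogonal Grassmannian has canonical bundle $(\det S)^{q-a-1}$, and
$\det S^\perp\simeq\det S$. So the canonical bundle of $\wt N$ is the pull-back
of $(\det S)^{b-1}$, and its inverse is globally generated. By
Grauert--Riemenschneider vanishing with a globally generated twist, the higher
direct images of $\cO_{\wt N}$ on $N_L$ are zero.
\end{proof}

Let $\mathcal G$ be the component of the variety of Lagrangian subspaces of $E_+$
which contains $\im\mu(e)$, and set
\[
\mathcal S=\{(L,y)\in\mathcal G\times S^2E_+:y\in S^2L\},\qquad
\mathcal N=\{(L,z)\in\mathcal G\times\p:z\in N_L\}.
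\]
By Lemma~\ref{lem:N}, $\mathcal N$ is irreducible with rational singularities.
The pairs with $z$ injective and $\mu(z)$ of rank $a$ form an open subset of
$\mathcal N$, which maps injectively into $\cO_\lambda$ with $e$ in the image.
Hence $\mathcal N$ maps properly and birationally onto $\ol{Ke}$. Similarly,
$\mathcal S$ is a resolution of $Y=\ol{\SO(E_+)\mu(e)}$, so
$R\Gamma(\mathcal S,\cO)=\C[Y]$ by Section~\ref{sss:AI}.

Now $\mathcal S$ is the zero scheme of a section of the bundle $S^2E_+/S^2L$, of
rank $c$, and $\mathcal N$ is the zero scheme of its pull-back by $\mu$. Both
have codimension $c$, so both are resolved by the Koszul complexes of these
sections. It follows that
\[
R\Gamma(\mathcal N,\cO)\simeq
\C[Y]\otimes^{\mathbf L}_{\C[S^2E_+]}\C[\p].
\]
The right-hand side has no cohomology in positive degree, and its $H^0$ is a
quotient of $\C[\p]$. As in Step~3 of Proposition~\ref{prop:induction},
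$\ol{Ke}$ has rational singularities. This completes the proof of
Theorem~\ref{thm:main}.

\subsection{Regular functions}
Let $\{h,e,f\}$ be an $\mathfrak{sl}(2)$-triple with $h\in\gk$ and $f\in\p$, and
grade $\gk$ and $\p$ by the eigenvalues of $h$. Let $P\subset K$ be the parabolic
subgroup with Lie algebra $\gk_{\geq0}$. Choose a maximal torus and a Borel
subgroup $T\subset B\subset P$ with $h\in\operatorname{Lie}T$. Let $W_K$ be the
Weyl group, and let $\rho_K$ be the half-sum of the roots of $B$. Define
polynomials $\mathcal P_\mu(t)$ by
\[
\prod_\beta\frac1{1-t\,\mathrm e^\beta}
=\sum_\mu\mathcal P_\mu(t)\,\mathrm e^\mu,
\]
where $\beta$ runs over the weights of $\p_{\geq2}$, counted with multiplicity.
We write $V(\nu)$ for the simple $K$-module of highest weight $\nu$.

\begin{corollary}\label{cor:mult}
Suppose that $\ol{Ke}$ is normal; in types \textup{CII} and \textup{DIII} this is
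no restriction. Then, for every dominant weight $\nu$,
\[
\sum_{d\geq0}\dim\Hom_K\big(V(\nu)^*,\C[\ol{Ke}]_d\big)\,t^d
=\sum_{w\in W_K}(-1)^{\ell(w)}\,\mathcal P_{w(\nu+\rho_K)-\rho_K}(t).
\]
\end{corollary}

\begin{proof}
The map $K\times_P\p_{\geq2}\to\ol{Ke}$ is a resolution of singularities
\cite{He}. By Theorem~\ref{thm:main}, the homogeneous bundle on $K/P$ with fibre
$\Sym^d\p_{\geq2}^*$ has no higher cohomology, and its space of sections is
$\C[\ol{Ke}]_d$. Pull it back to $K/B$, filter it by line bundles, and compute
the Euler characteristic by the Borel--Weil--Bott theorem.
\end{proof}

\begin{remark}\label{rem:open}
The same formula holds for the normalization of $\ol{Ke}$ whenever this has
rational singularities. For adjoint orbits that is always the case, by Hinich
\cite{Hi} and Panyushev \cite{Pa}. We do not know whether it is always the case
for the non-normal closures of types AI, BDI and CI. At a gap, the inequality in
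Step~2 of Proposition~\ref{prop:induction} fails by one.
\end{remark}

\appendix
\section{The classical symmetric pairs}\label{A}

In the table, $\ast$ is a one-element set and $\iota$ exchanges $+$ and $-$. The
last column lists the lengths $j$ for which $(j,v)$ is orthogonal; this does not
depend on $v$.
\[
\begin{array}{l|l|c|c|c|r|l|l}
&\g&I&\sigma&\tau&\varepsilon&\hK&j\\ \hline
\mathrm{AI}&\mathfrak{sl}(n)&\ast&\mathrm{id}&\mathrm{id}&1&
 \mathrm O(n)&\text{all}\\
\mathrm{AII}&\mathfrak{sl}(2n)&\ast&\mathrm{id}&\mathrm{id}&-1&
 \mathrm{Sp}(2n)&\text{none}\\
\mathrm{AIII}&\mathfrak{sl}(p+q)&1,2,3,4&(14)(23)&(13)(24)&1&
 \GL(p)\times\GL(q)&\text{none}\\
\mathrm{BDI}&\mathfrak{so}(p+q)&+,-&\iota&\mathrm{id}&1&
 \mathrm O(p)\times\mathrm O(q)&\text{odd}\\
\mathrm{CII}&\mathfrak{sp}(2p+2q)&+,-&\iota&\mathrm{id}&-1&
 \mathrm{Sp}(2p)\times\mathrm{Sp}(2q)&\text{none}\\
\mathrm{CI}&\mathfrak{sp}(2n)&+,-&\mathrm{id}&\iota&1&
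 \GL(n)&\text{even}\\
\mathrm{DIII}&\mathfrak{so}(2n)&+,-&\mathrm{id}&\iota&-1&
 \GL(n)&\text{none}
\end{array}
\]
In types AI and AII, $\p$ is the traceless part of $\hp$, which contains all the
nilpotent elements. In the other types $\hp\simeq\p$, as follows.
\begin{itemize}
\item[-] In type AIII, $\psi$ identifies $E_3\oplus E_4$ with the dual of
$E_1\oplus E_2$, and $\hp\simeq\Hom(E_1,E_2)\oplus\Hom(E_2,E_1)$.
\item[-] In types BDI and CII, $\hp\simeq E_+\otimes E_-$. Changing the sign of
the block $E_-\to E_+$ turns self-adjoint operators into skew-adjoint ones, and
does not change diagrams.
\item[-] In types CI and DIII, $\psi$ identifies $E_-$ with $E_+^*$, and $\hp$ is
$S^2E_+\oplus S^2E_+^*$ or $\Lambda^2E_+\oplus\Lambda^2E_+^*$, respectively.
\end{itemize}

In type AI the diagram is a partition, and a gap is a positive integer which is
smaller than the largest part and is not a part. In types BDI and CI the diagrams
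are the usual signed Young diagrams \cite{Oh2,CM}. A gap is a pair $(j,s)$, with
$j$ odd in type BDI and even in type CI, such that some row longer than $j$ ends
in $s$ and no row of length $j$ ends in $s$. The existence of a gap is unaffected
if rows are labelled by their first box instead of their last.

\end{document}
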